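\documentclass{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\sB}{\mathsf B}
\newcommand{\sF}{\mathsf F}
\newcommand{\sN}{\mathsf N}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bw}{{\textstyle\bigwedge}}

\title{Log canonical rings of hyperplane arrangements are Koszul}
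\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the log canonical ring of the complement of any hyperplane arrangement is Koszul, over a field whose characteristic is zero or exceeds the number of hyperplanes. Keel and Tevelev proved this for $M_{0,n}$. We deduce it from a vanishing theorem for tensor products of tautological bundles on the permutohedral variety. The same theorem shows that the modules of logarithmic forms have linear resolutions.
\end{abstract}

\maketitle

\section{Introduction}

Fix a set $E$ with $n$ elements, and an algebraically closed field $\kk$ of characteristic zero or greater than $n$. Write $\PP T=(\kk^*)^E/\kk^*$. A linear subspace $L\subseteq\kk^E$ that lies in no coordinate hyperplane defines a hyperplane arrangement complement $\PP L\cap\PP T$, and every essential arrangement arises in this way. The closure of $\PP L\cap\PP T$ in the permutohedral variety $X_E$ is the \emph{wonderful compactification} $W_L$ of \cite{dCP95}, whose boundary $\partial W_L$ has simple normal crossings.

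\begin{defn}
The \emph{log canonical ring} of the arrangement is
\[
R_L=\bigoplus_{d\ge0}H^0\big(W_L,\cO(d(K_{W_L}+\partial W_L))\big).
\]
\end{defn}

For a connected arrangement, $\operatorname{Proj}R_L$ is Kapranov's visible contour \cite{Kap93}, which is the log canonical compactification of $\PP L\cap\PP T$ \cite[Theorem 2.2]{HKT06}. For braid arrangements these are the moduli spaces of stable pointed rational curves, and Keel and Tevelev \cite{KT09} showed that $R_L$ is then Koszul. Recall that a graded module has a \emph{linear resolution} if it has a free resolution whose $i$-th term is generated in degree $i$. A graded algebra is \emph{Koszul} if its residue field has a linear resolution.

Is $R_L$ Koszul for every arrangement? Our main results say that it is.

\begin{thm}\label{thm:main}
The ring $R_L$ is Koszul for every $L$.
\end{thm}

In particular, the homogeneous ideal of a visible contour is generated by quadrics. For a more general statement we use the \emph{tautological bundles} of \cite{BEST23}. For any subspace $L\subseteq\kk^E$, they form an exact sequence $0\to\cS_L\to\cO_{X_E}^{\oplus E}\to\cQ_L\to0$ of equivariant vector bundles, in which $\cS_L$ has fiber $t^{-1}L$ at $t\in\PP T$. The log canonical bundle of $W_L$ is $\det\cQ_L|_{W_L}$.

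\begin{thm}\label{thm:general}
Let $L_1=L$, let $L_2,\dots,L_p\subseteq\kk^E$ be arbitrary subspaces, and put $\cL=\bigotimes_{i=1}^p\det\cQ_{L_i}$. Then the ring $R=\bigoplus_{d\ge0}H^0(W_L,\cL^d)$ is Koszul. For every $q\ge0$, the $R$-module
\[
\bigoplus_{d\ge0}H^0\big(W_L,\Omega^q(\log\partial W_L)\otimes\cL^d\big)
\]
has a linear resolution.
\end{thm}

Both theorems come from the following vanishing theorem, in which each factor of $\det\cQ$ improves the range of vanishing by one. We write $x_+=\max(x,0)$.

\begin{thm}\label{thm:vanish}
Let $s,d\ge0$, and let $L_1,\dots,L_s\subseteq\kk^E$ be subspaces. Let $\cN$ be a nef line bundle on $X_E$ such that $\cN\otimes(\det\cQ_{L_i})^{-d}$ is nef for each $i$. Then
\[
H^j(\cQ_{L_1}^\vee\otimes\dots\otimes\cQ_{L_s}^\vee\otimes\cN)=0
\quad\text{and}\quad
H^j(\cS_{L_1}\otimes\dots\otimes\cS_{L_s}\otimes\cN)=0
\]
for all $j>(s-d)_+$.
\end{thm}

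This range is what we need in order to control iterated kernel bundles. For a globally generated sheaf $\cF$ on $W_L$, let $M_\cF$ be the kernel of $H^0(\cF)\otimes\cO\to\cF$.

\begin{thm}\label{thm:class}
In the setting of Theorem~\ref{thm:general}, there is a class $\mathfrak G$ of coherent sheaves on $W_L$ that contains $\cL$ and all $\Omega^q(\log\partial W_L)$, and has the following property. Every $\cF\in\mathfrak G$ is globally generated, satisfies $H^j(\cF\otimes\cL^d)=0$ for $j>0$ and $d\ge0$, and has $M_\cF\otimes\cL\in\mathfrak G$.
\end{thm}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:general}, assuming Theorem~\ref{thm:class}]
Put $\Gamma_*(\cF)=\bigoplus_{d\ge0}H^0(\cF\otimes\cL^d)$. For $\cF\in\mathfrak G$, the sequence
\[
0\to\Gamma_*(M_\cF\otimes\cL)(-1)\to H^0(\cF)\otimes R\to\Gamma_*(\cF)\to0
\]
is exact. This is clear in degree $0$, and in degree $d\ge1$ it follows from $H^1(M_\cF\otimes\cL^d)=0$. Splicing such sequences gives a linear resolution of $\Gamma_*(\cF)$. Since $\Gamma_*(\cL)(-1)$ is the irrelevant ideal of $R$, the ring $R$ is Koszul. Theorem~\ref{thm:main} is the case $p=1$.
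\end{proof}

\subsection*{Previous works}
The proof in \cite{KT09} is in characteristic zero. It uses the tower of forgetful maps between the moduli spaces, which has no analogue for a general arrangement. For all arrangements, Eur \cite{Eur23} proved that the log canonical bundle has no higher cohomology. Eur, Fink, and Larson \cite{EFL25} proved that $R_L$ is generated in degree one and is Cohen--Macaulay. Hollering, Pavlov, and Pratt \cite[Section 4]{HPP26} showed that quadrics cut out the visible contour as a scheme.

Vanishing theorems for Schur functors of tautological bundles appear in \cite{BF22, Eur23, Liu25}. Our Proposition~\ref{prop:easy} is a variant of those results, and the new content of Theorem~\ref{thm:vanish} is the case $d\ge2$. We pass from $X_E$ to $W_L$ by the Koszul complex, as in \cite[Section 4]{Eur23}. Iterated kernel bundles are a standard route to the Koszul property; see \cite{Par93}.

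\subsection*{Organization}
Section~\ref{sec:perm} expresses the cohomology groups of Theorem~\ref{thm:vanish} through chains of flats of a submodular function. Section~\ref{sec:proof} proves that theorem by restricting to flats and contracting them. Section~\ref{sec:wonderful} deduces Theorem~\ref{thm:class}, and Section~\ref{sec:questions} lists what remains open.

\section{Permutohedral varieties}\label{sec:perm}

All set functions are integer valued and vanish at $\varnothing$. Let $\sB$ be the set of nonempty proper subsets of $E$. The \emph{permutohedral variety} $X_E$ is the smooth projective toric compactification of $\PP T$ with one boundary divisor $D_S$ for each $S\in\sB$, and one cone for each chain in $\sB$. We label the divisors so that, after normalizing the homogeneous coordinates, $t_e$ has a simple pole along $D_S$ for $e\in S$ and has order zero otherwise.

For $\nu\colon2^E\to\ZZ$, let $\cN_\nu$ be the line bundle of homogeneous functions of degree $\nu(E)$ with pole order at most $\nu(S)$ along each $D_S$. Every line bundle has this form, and $\cN_\nu$ is nef if and only if $\nu$ is submodular \cite[Section 2.7]{BEST23}.

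Given $L_1,\dots,L_s\subseteq\kk^E$, let $V^i=\kk^E/L_i$. Let $V^i_S\subseteq V^i$ be the image of $\kk^S$, and put $\rho_i(S)=\dim V^i_S$. Then $\det\cQ_{L_i}\simeq\cN_{\rho_i}$.

We will use two standard facts. First, the involution $t\mapsto t^{-1}$ of $X_E$ exchanges $\cS_L$ with $\cQ_{L^\perp}^\vee$, and hence $\det\cQ_L$ with $\det\cQ_{L^\perp}$. So the two statements of Theorem~\ref{thm:vanish} are equivalent. Second, by our assumption on $\kk$, exterior and symmetric powers of degree at most $n$ are summands of tensor powers. For $a\le n$ there is an exact sequence
\begin{equation}\label{eq:res}
\cdots\to\Sym^2\cS_L\otimes\bw^{a-2}\kk^E\to\cS_L\otimes\bw^{a-1}\kk^E\to\cO\otimes\bw^a\kk^E\to\bw^a\cQ_L\to0.
\end{equation}
Likewise, the bundles $\Sym^b\cQ_L^\vee\otimes\bw^{a-b}\kk^E$ resolve $\bw^a\cS_L^\vee$.

\begin{defn}
Let $\tau\colon2^E\to\ZZ$. For $S\subseteq E$, let $T_S\subseteq V^1\otimes\dots\otimes V^s$ be the span of the tensors $x_1\otimes\dots\otimes x_s$ such that $x_i\in V^i_S$ for more than $\tau(S)$ indices $i$. For $\mathsf P\subseteq\sB$, let $C(\mathsf P,\tau)$ be the chain complex with
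\[
C_0=V^1\otimes\dots\otimes V^s,\qquad
C_j=\bigoplus_{S_1\subsetneq\dots\subsetneq S_j\text{ in }\mathsf P}T_{S_1}\cap\dots\cap T_{S_j}.
\]
Its differential is the alternating sum of the inclusions that omit one set.
\end{defn}

For a single chain, we can choose bases of the $V^i$ adapted to the flags $V^i_{S_1}\subseteq\dots\subseteq V^i_{S_j}$. All the $T_{S_k}$ are then spanned by \emph{monomials}, meaning tensor products of basis vectors. We say that a factor $x_i$ \emph{lies in} $S$ if $x_i\in V^i_S$.

\begin{lem}\label{lem:klyachko}
The weight spaces of $H^j(\cQ_{L_1}^\vee\otimes\dots\otimes\cQ_{L_s}^\vee\otimes\cN_\nu)$ are dual to the spaces $H_j(C(\sB,\tau))$, where $\tau$ ranges over the functions with $\nu-\tau$ modular and $\tau(E)=s$.
\end{lem}

\begin{proof}
Consider an equivariant vector bundle on a smooth complete toric variety. Let $U$ be its space of sections of a given weight over the torus, and let $U_r\subseteq U$ consist of those regular along the divisor of a ray $r$. Klyachko \cite[Section 4]{Kly89} showed that the cohomology in this weight is computed by the natural complex with $j$-th term
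$\bigoplus_{\dim\sigma=j}U/\sum_{r\subseteq\sigma}U_r$.

The fiber of $\cQ_{L_i}^\vee$ at $t$ is $tL_i^\perp$. So in our case $U$ is spanned by the sections $t^u\,(tc_1)\otimes\dots\otimes(tc_s)$, where $c_i\in L_i^\perp=(V^i)^\vee$ and $u\in\ZZ^E$ is fixed with $u(E)+s=\nu(E)$. Choose a basis of $L_i^\perp$ containing a basis of the annihilator of $V^i_S$. The corresponding sections $tc$ form a frame at the generic point of $D_S$, once those not annihilating $V^i_S$ are multiplied by a local equation of $D_S$. Hence the sections in $U$ that are regular along $D_S$ form the annihilator of $T_S$ for $\tau=\nu-u$. Now dualize.
\end{proof}

Let $\delta$ be a submodular function. A \emph{flat} of $\delta$ is a set $F$ with $\delta(S)>\delta(F)$ for all $S\supsetneq F$. Among the supersets of a set $S$ on which $\delta$ is smallest, there is a largest one, denoted $\cl S$. By submodularity, it is the smallest flat containing $S$. Let $\sF\subseteq\sB$ consist of the flats, and let $\sN=\{S\in\sB:\cl S\ne E\}$. For $A\ne\varnothing$, define
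\[
\delta_A(S)=\begin{cases}\delta(S)-1&\text{if }A\subseteq S,\\ \delta(S)&\text{otherwise.}\end{cases}
\]
Note that $\delta_A-\delta$ is submodular.

For a flat $Z$, the \emph{restriction} of the data $(E;L_1,\dots,L_s;\delta)$ to $Z$ has ground set $Z$, subspaces $L_i\cap\kk^Z$, and function $\delta$. The \emph{contraction} by $Z$ has ground set $E\setminus Z$, the projections of the $L_i$, and function $S\mapsto\delta(S\cup Z)-\delta(Z)$. These operations replace $V^i$ by $V^i_Z$ and by $V^i/V^i_Z$. Their flats correspond to the flats below $Z$ and above $Z$.

\begin{lem}\label{lem:flats}
Let $\delta$ be submodular.
\begin{enumerate}
\item For $\tau=\delta$ or $\tau=\delta_A$, the inclusion $C(\sF,\tau)\subseteq C(\sN,\tau)$ is a quasi-isomorphism.
\item Suppose that $\delta(E)=s$ and that $C(\sB,\delta)$ has nonzero homology in some positive degree. Then $B=\cl\varnothing$ satisfies $B\ne E$ and $\delta(B)=0$. Moreover, $C(\sB,\delta)$ is quasi-isomorphic to the complex $C(\sF,\delta)$ of the contraction by $B$, whose function is positive on nonempty sets.
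\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\tau(\cl S)\le\tau(S)$, so $T_S\subseteq T_{\cl S}$. Thus $\cl$ induces a retraction of complexes, with chains that have a repeated set sent to zero. It is homotopic to the identity by the prism operator
\[
(S_1,\dots,S_j)\mapsto\sum_k(-1)^k(S_1,\dots,S_k,\cl S_k,\dots,\cl S_j).
\]

(2) If $\cl S=E$, then $\delta(S)\ge s$ and $T_S=0$. So $C(\sB,\delta)=C(\sN,\delta)$, which shows that $B\ne E$. If $B=\varnothing$, we are done by (1). Otherwise $B$ is the least element of $\sF$. The subcomplex of $C(\sF,\delta)$ with coefficients in $T_B$ is a cone with apex $B$, and so is exact. If $\delta(B)<0$, it is the whole complex, contrary to assumption. So $\delta(B)=0$, and the quotient by this subcomplex is the complex of the contraction.
\end{proof}

\begin{prop}\label{prop:easy}
\leavevmode
\begin{enumerate}
\item For any nef $\cN$, the two groups in Theorem~\ref{thm:vanish} vanish for $j\ge\max(s,1)$.
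\item If $\tau-\sum_{i=1}^s\rho_i$ is submodular and $\tau(E)\ge s-1$, then $H_j(C(\sB,\tau))=0$ for $j>0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Lemmas~\ref{lem:klyachko} and \ref{lem:flats}, it suffices to treat $C(\sF,\delta)$ where $\delta$ is positive on nonempty sets and $\delta(E)=s$. Along a chain in $\sF$, the values of $\delta$ increase strictly and lie in $\{1,\dots,s-1\}$.

(2) Lowering $\tau(E)$ preserves submodularity and does not change the complex, so assume $\tau(E)\le s$. Let $\nu=\tau-\sum\rho_i$. If $\tau(E)=s$, the complex computes a weight space of the cohomology of
\[
\cN_\nu\otimes\bigotimes_i(\cQ_{L_i}^\vee\otimes\det\cQ_{L_i}).
\]
If $\tau(E)=s-1$, the same holds after tensoring with the line bundle $\cS_{\kk(1,\dots,1)}$, which is the line bundle of the indicator function of $\{E\}\subseteq2^E$. Each $\cQ_{L_i}^\vee\otimes\det\cQ_{L_i}$ is an exterior power of $\cQ_{L_i}$. By \eqref{eq:res}, our bundle therefore has a left resolution whose $b$-th term is a sum of summands of products of $\cN_\nu$ with at most $b+1$ tautological subbundles. By (1), this term has $H^{j+b}=0$ for $j>0$.
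\end{proof}

\section{Proof of Theorem~\ref{thm:vanish}}\label{sec:proof}

Proposition~\ref{prop:easy}(1) covers $d\le1$, so fix $d\ge2$.

\begin{defn}
A \emph{system} is a tuple $(E;L_1,\dots,L_s;\delta)$ such that $\delta$ is positive on nonempty sets, and $\delta$ and all $\delta-d\rho_i$ are submodular. Its \emph{length} is $s$ and its \emph{rank} is $m=\delta(E)$. We write $C=C(\sF,\delta)$ and $C_A=C(\sF,\delta_A)$, so that $C_E=C$.
\end{defn}

Omitting some of the $L_i$ gives a system. So does restricting to or contracting by a flat in $\sF$. By Lemmas~\ref{lem:klyachko} and \ref{lem:flats}, Theorem~\ref{thm:vanish} follows from the case $s=m$ of the next proposition.

\begin{prop}\label{prop:main}
For a system with $s\le m+1$, we have $H_j(C)=0$ for all $j>(\min(s,m)-d)_+$, except that $H_1(C)$ may be nonzero when $(s,m)=(d+1,d)$.
\end{prop}

The main difficulty is to keep the exception from spreading to higher rank, which is the purpose of Lemma~\ref{lem:base}. We begin with short systems.

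\begin{lem}\label{lem:short}
Suppose $s\le d$. If $s\le m+1$, then $C$ has homology only in degree $0$. If $s\le m$, then so does $C_A$ for every $A\ne\varnothing$.
\end{lem}

\begin{proof}
Let $\tau$ be $\delta$ in the first case and $\delta_A$ in the second. Since
\[
\delta-\sum_i\rho_i=\Big(1-\frac sd\Big)\delta+\frac1d\sum_i(\delta-d\rho_i),
\]
the function $\tau-\sum\rho_i$ is submodular. Also $\tau(S)\ge s-1$ whenever $\cl S=E$.

Pass from $\sN$ to $\sB$ by adding sets $S$ one at a time, in order of increasing size. The quotient complex at each step consists of the chains ending in $S$. It is zero if $\tau(S)\ge s$. If $\tau(S)=s-1$, then $T_S=\bigotimes V^i_S$, and the quotient is the complex $C(\sB,\tau)$ on the ground set $S$, shifted up by one degree. By Proposition~\ref{prop:easy}(2), it has homology only in degree $1$. Hence, for $j>0$, the space $H_j(C(\sN,\tau))$ injects into $H_j(C(\sB,\tau))$, which vanishes by the same proposition. We conclude by Lemma~\ref{lem:flats}(1).
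\end{proof}

Restriction and contraction enter through the following observation.

\begin{lem}\label{lem:lower}
Suppose that $\tau$ and $\tau'$ agree on $\sF$, except that $\tau(Z)=a$ and $\tau'(Z)=a-1$ for one flat $Z$. Then
\[
C(\sF,\tau')/C(\sF,\tau)\simeq\bigoplus_{I\subseteq\{1,\dots,s\},\ |I|=a}(C^-_I\otimes C^+_I)[1].
\]
Here $C_I^-$ is the complex on the flats strictly between $\varnothing$ and $Z$, formed with $(V^i_Z)_{i\in I}$ and $\tau$. The complex $C_I^+$ is the one on the flats strictly between $Z$ and $E$, formed with $(V^i/V^i_Z)_{i\notin I}$ and $\tau-a$. The shift $[1]$ raises homological degrees by one.
\end{lem}

\begin{proof}
Only chains through $Z$ survive in the quotient. Their coefficients lie in
\[
T'_Z/T_Z=\bigoplus_{|I|=a}\ \bigotimes_{i\in I}V^i_Z\otimes\bigotimes_{i\notin I}V^i/V^i_Z.
\]
Take a monomial whose factors in $Z$ are those indexed by $I$. Only these factors can lie in a flat below $Z$, and all $a$ of them lie in each flat above $Z$. This gives the stated conditions on the two parts of the chain.
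\end{proof}

Call a flat $F$ \emph{small} if $\delta(F)\le d$. The next lemma puts the linear relations on all small flats into triangular form at once. Its proof uses Welsh's form of Hall's theorem \cite{Wel71}:

\begin{quote}
Let $\nu$ be submodular, and suppose that each of finitely many tokens comes with a nonempty allowed subset of $E$. If for every $S$ at most $\nu(S)$ tokens have their allowed set inside $S$, then each token can be placed on an element of its allowed set so that every $S$ receives at most $\nu(S)$ tokens.
\end{quote}

The theorem is usually stated for increasing $\nu$. To get the form above, apply it to $S\mapsto\min_{S'\supseteq S}\nu(S')$.

\begin{lem}\label{lem:order}
Consider a system with $s\ge1$, and let $v_e\in V^1$ be the image of the $e$-th basis vector. There is a total order on $E$ such that, for each $e$, the set of small flats
\[
\big\{G\ni e:\ v_e\in\operatorname{span}(v_f:f\in G,\ f<e)\big\}
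\]
is either empty or has a least element under inclusion.
\end{lem}

\begin{proof}
Put $\Lambda_S=L_1\cap\kk^S$. The function $\nu(S)=\delta(S)+d\dim\Lambda_S$ is submodular. To each small flat $F$, \emph{attach} vectors of $\Lambda_F$ that form a basis modulo $\sum_{F'\subsetneq F}\Lambda_{F'}$, where $F'$ runs over flats. The vectors attached to subflats of $F$ then span $\Lambda_F$. The support of a vector attached to $F$ has closure $F$.

Given linearly independent attached vectors, we give each of them $d$ tokens, allowed on its support. We may add \emph{extra} tokens, provided that for every $S$ at most $\delta(S)$ of these have their allowed set inside $S$. Then all tokens can be placed with at most $\nu(S)$ in each $S$. A token placed in $F$ is \emph{native} to $F$ if it belongs to a vector attached to a subflat of $F$, and is \emph{foreign} to $F$ otherwise. If we use all but $k$ of the vectors attached to subflats of $F$, then $F$ has at least $d(\dim\Lambda_F-k)$ native tokens. Therefore
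\begin{equation}\label{eq:foreign}
F\text{ has at most }\delta(F)+dk\text{ foreign tokens.}
\end{equation}

\smallskip\noindent\emph{Step 1: the attached vectors are linearly independent.}
If not, choose a minimal downward closed set $\mathsf I$ of small flats whose attached vectors are dependent. Let $k\ge1$ be the dimension of their space of relations. Let $F_1,\dots,F_t$ be the maximal elements of $\mathsf I$, numbered so that $r=\delta(F_1)$ is largest. By minimality, every nonzero relation involves a vector attached to each $F_i$. The choice of the attached vectors forces $t\ge2$.

Assign each member of $\mathsf I$ to some $F_i$ containing it. Grouping terms, we can write a basis of the relations as
\[
\ell_{1j}+\dots+\ell_{tj}=0\qquad(1\le j\le k),\qquad\ell_{ij}\in\Lambda_{F_i}.
\]
For each $i$, the vectors $\ell_{i1},\dots,\ell_{ik}$ are independent modulo $\sum_{F'\subsetneq F_i}\Lambda_{F'}$. So we may assume that they are among the vectors attached to $F_i$. This changes neither the number nor the span of the vectors attached to $\mathsf I$. Discarding $\ell_{11},\dots,\ell_{1k}$ does not change the span either, so the remaining vectors attached to $\mathsf I$ are independent.

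Place their tokens, together with $r$ extra tokens allowed on $\supp\ell_{11}$ and one extra token allowed on $F_1\cup\dots\cup F_t$. This is permitted. Indeed, $\delta(S)\ge r$ when $S\supseteq\supp\ell_{11}$, and $\delta(S)\ge r+1$ when $S\supsetneq F_1$.

Now count the pairs consisting of an index $i$ and a token foreign to $F_i$. By \eqref{eq:foreign}, there are at most $tr+dk$. On the other hand, the relations show that each element of $\supp\ell_{ij}$ lies in some $F_{i'}$ with $i'\ne i$. So each of the $dk(t-1)$ tokens of the $\ell_{ij}$ with $i\ge2$ is counted at least once. Each of the first $r$ extra tokens is counted at least twice, and the last one at least once. Hence
\[
dk(t-1)+2r+1\le tr+dk,\qquad\text{that is,}\qquad(t-2)(r-dk)\ge1.
\]
This contradicts $t\ge2$ and $r\le d$.

\smallskip\noindent\emph{Step 2: pivots exist.}
Write the attached vectors as $\ell_\alpha$, with $\ell_\alpha$ attached to $F_\alpha$. We claim that every nonempty set $J$ of indices contains an $\alpha$, with an element $e\in\supp\ell_\alpha$, such that
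\[
\beta\in J\text{ and }e\in F_\beta\quad\Longrightarrow\quad F_\alpha\subseteq F_\beta.
\]
By Step 1 we may place the tokens of all attached vectors, together with one extra token allowed on $\bigcup_{\beta\in J}F_\beta$. If the claim fails, each of the $d|J|$ tokens belonging to $J$ is foreign to some $F_\beta$ with $\beta\in J$. So is the extra token. But each $F_\beta$ has at most $d$ foreign tokens by \eqref{eq:foreign}, a contradiction.

\smallskip\noindent\emph{Step 3: elimination.}
Start with $J$ the set of all indices, and take $(\alpha,e)$ as in Step 2. Subtract multiples of $\ell_\alpha$ from the other $\ell_\beta$ with $\beta\in J$ to make them vanish at $e$. Only vectors with $F_\beta\supseteq F_\alpha$ change, so we still have a valid choice of attached vectors. Remove $\alpha$ from $J$ and repeat. We obtain pairs $(\alpha_1,e_1),(\alpha_2,e_2),\dots$ such that $\ell_{\alpha_k}$ is nonzero at $e_k$ and zero at $e_1,\dots,e_{k-1}$.

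Order $E$ so that $e_1>e_2>\cdots$ are its largest elements. The largest element in the support of a nonzero combination of the $\ell_{\alpha_k}$ is $e_k$, for the least $k$ that occurs. Let $G$ be a small flat containing $e$. Then $v_e\in\operatorname{span}(v_f:f\in G,\ f<e)$ if and only if $e$ is the largest element in the support of a vector of $\Lambda_G$. This holds if and only if $e=e_k$ and $F_{\alpha_k}\subseteq G$ for some $k$.
\end{proof}

\begin{lem}\label{lem:base}
If $s\le m+1$ and $\min(s,m)\le d+1$, then $H_j(C)=0$ for $j\ge2$.
\end{lem}

\begin{proof}
We induct on $s$, the case $s=0$ being clear. Let $C'_A$ denote the complexes of the system with $L_1$ omitted. A flat $G\in\sF$ can occur in $C$ or in $C'_A$ only if $\delta(G)\le s-1$. Since also $\delta(G)\le m-1$, such a flat is small.

We first claim that for $e\in F\subseteq E$, the complex $C'_e/C'_F$ has homology only in degree $1$. Pass from $\delta_F$ to $\delta_e$ by lowering the values at the flats $Z$ with $e\in Z$ and $F\not\subseteq Z$, one at a time and in order of increasing size. Lemma~\ref{lem:lower} describes each successive quotient, with $a=\delta(Z)$. The quotient is zero unless $a\le s-1$, and then $a\le d$. The factor $C^-_I$ is the complex $C_e$ of a system of length $a$ and rank $a$. The factor $C^+_I$ is the complex $C_{F\setminus Z}$ of a system of length $s-1-a$ and rank $m-a$. Here $s-1-a\le m-a$, and $s-1-a\le d$ because $s\le d+2$ and $a\ge1$. By Lemma~\ref{lem:short}, both factors have homology only in degree $0$. This proves the claim.

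Taking $F=E$ and applying the induction hypothesis to $C'_E$, we also get $H_j(C'_e)=0$ for $j\ge2$.

Now order $E$ as in Lemma~\ref{lem:order}. Tensoring with $v_e$ defines a chain map $C'_e\to C$. Let $C_{\le e}$ and $C_{<e}$ be the sums of the images of the $C'_f$ with $f\le e$ and with $f<e$.

To identify $C_{\le e}/C_{<e}$, fix a chain of flats and adapted bases of $V^2,\dots,V^s$. Consider the monomials $\mu\in V^2\otimes\dots\otimes V^s$ that have at least $\delta(G)$ factors in each flat $G$ of the chain. Let $G(\mu)$ be the first flat of the chain for which equality holds, or $E$ if there is none. The coefficient space of the chain in $C$ is
\[
\bigoplus_\mu V^1_{G(\mu)}\otimes\mu,
\]
and its coefficient space in $C'_A$ is spanned by the $\mu$ with $A\subseteq G(\mu)$. Thus the $C_{\le e}$ exhaust $C$. The kernel of the surjection $C'_e\to C_{\le e}/C_{<e}$ is spanned by the $\mu$ with
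\[
e\in G(\mu)\quad\text{and}\quad v_e\in\operatorname{span}(v_f:f\in G(\mu),\ f<e).
\]
If $v_e\notin\operatorname{span}(v_f:f<e)$, this kernel is zero. Otherwise it equals $C'_F$, where $F$ is the least flat given by Lemma~\ref{lem:order}, or $F=E$ if the set in that lemma is empty. So every $C_{\le e}/C_{<e}$ is isomorphic to $C'_e$ or to some $C'_e/C'_F$. Neither has homology in degrees $j\ge2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Put $k=\min(s,m)$. Lemmas~\ref{lem:short} and \ref{lem:base} settle all cases with $k\le d+1$. Suppose $k\ge d+2$, and induct on $|E|+s$.

Let $C'$ be the complex of the system with $L_1$ omitted. By induction, the subcomplex $V^1\otimes C'\subseteq C$ has no homology above degree $k-d$. This subcomplex is obtained by not counting the first factor in the definition of each $T_Z$. We enlarge it to $C$ by letting the first factor count at one flat $Z$ at a time, in order of increasing size.

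Put $a=\delta(Z)$. The monomials added at $Z$ have their first factor in $Z$, along with exactly $a$ others. So we may assume $1\le a\le k-1$. The first factor already counts at the flats below $Z$, and does not yet count at those above. As in Lemma~\ref{lem:lower}, the successive quotient is therefore a direct sum of complexes $(C^-\otimes C^+)[1]$, where
\begin{itemize}
\item $C^-$ is the complex of a restriction to $Z$, of length $a+1$ and rank $a$, and
\item $C^+$ is the complex of a contraction by $Z$, of length $s-1-a\le k-a$ and rank $m-a$.
\end{itemize}
By induction, $C^+$ has no homology above degree $(k-a-d)_+$. Likewise $C^-$ has none above degree $0$, $1$, or $a-d$, according as $a<d$, $a=d$, or $a>d$. In these three cases, the quotient has no homology above degree
\[
1+(k-a-d)_+,\qquad 2+(k-2d)_+,\qquad 1+a-d+(k-a-d)_+.
\]
Each of these is at most $k-d$, because $1\le a\le k-1$, $d\ge2$, and $k\ge d+2$.
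\end{proof}

\section{Wonderful compactifications}\label{sec:wonderful}

We return to the setting of Theorem~\ref{thm:general}, and write $W=W_L$ and $\cF(d)=\cF\otimes\cL^d$. We need two facts from \cite[Theorems 7.10 and 8.8]{BEST23}.

\begin{lem}\label{lem:W}
The subvariety $W\subseteq X_E$ is the zero scheme of a regular section of $\cQ_L$. There is an exact sequence $0\to\cO_W\to\cS_L|_W\to\mathcal T_W(-\log\partial W)\to0$, whose first map is given by the vector $(1,\dots,1)$.
\end{lem}

Any coordinate function splits this sequence. So $\Omega^q(\log\partial W)$ is a summand of $\bw^q\cS_L^\vee|_W$, and $\det\cQ_L|_W$ is the log canonical bundle. The Koszul complex of the section shows that, for a vector bundle $\cF$ on $X_E$,
\begin{equation}\label{eq:koszul}
H^j(W,\cF)=0\quad\text{if}\quad H^{j+i}(X_E,\cF\otimes\bw^i\cQ_L^\vee)=0\text{ for all }i\ge0.
\end{equation}

A \emph{word of length $s$} is a tensor product of $s$ bundles that are either all among $\cQ_{L_1}^\vee,\dots,\cQ_{L_p}^\vee$, or all among $\cS_{L_1},\dots,\cS_{L_p}$.

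\begin{lem}\label{lem:words}
If $\cA$ is a word of length $s$ and $d\ge1$, then $H^j(W,\cA(d))=0$ for $j>(s-d)_+$. For words in the $\cQ_{L_i}^\vee$, this also holds for $d=0$.
\end{lem}

\begin{proof}
We check the condition in \eqref{eq:koszul}. It is immediate from Theorem~\ref{thm:vanish} if $\cA$ is a word in the dual quotient bundles, or if $i=0$. Suppose that $\cA$ is a word in the subbundles, and that $1\le i\le c=\operatorname{rank}\cQ_L$. Then
\[
\cA(d)\otimes\bw^i\cQ_L^\vee\simeq\cA\otimes\bw^{c-i}\cQ_L\otimes\cN,\qquad\cN=\cL^d\otimes(\det\cQ_L)^{-1}.
\]
By \eqref{eq:res}, it suffices to show that $H^{j+i+b}(\cA\otimes\Sym^b\cS_L\otimes\cN)=0$ for $0\le b\le c-i$. Theorem~\ref{thm:vanish} applies to $\cN$ with $d-1$ in place of $d$, and $j+i+b>(s+b-d+1)_+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Let $\mathfrak C$ be the smallest class of objects of $D^b(W)$ that is closed under extensions and direct summands and contains
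\[
\cA(d)[t]\qquad\text{for all words $\cA$ of length $s\ge0$, all $d\ge1$, and all $t\ge(s-d)_+$}.
\]
It is stable under $[1]$ and under $(1)$. Every $\cF\in\mathfrak C$ is concentrated in cohomological degrees at most $0$. By Lemma~\ref{lem:words}, so is $R\Gamma(\cF)$.

Let $M$ be the Fourier--Mukai functor whose kernel is the ideal sheaf of the diagonal in $W\times W$. It is an exact functor, with triangles $M(\cF)\to R\Gamma(\cF)\otimes\cO\to\cF$. We first prove the following.

\begin{itemize}
\item[$(*)$] Let $\cF$ be a tensor product of exterior powers of the $\cQ_{L_i}$, or of exterior powers of the $\cS_{L_i}^\vee$. If $\cF$ has no higher cohomology on $W$, then $M(\cF)(1)\in\mathfrak C$.
\end{itemize}

By \eqref{eq:res} and its analogue, $\cF$ has a finite left resolution whose $0$-th term is a trivial bundle $H\otimes\cO$, and whose $b$-th term is a sum of summands of words of length $b$. Let $\cF'$ be the kernel of $H\otimes\cO\to\cF$. Then $\cF'(1)$ is an iterated extension of summands of objects $\cA(1)[b-1]$, with $\cA$ a word of length $b\ge1$. So $\cF'(1)\in\mathfrak C$. The octahedral axiom gives a triangle
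\[
\cF'\to M(\cF)\to\operatorname{Cone}\big(H\to R\Gamma(\cF)\big)\otimes\cO,
\]
whose last term is a sum of copies of $\cO$ and $\cO[1]$. Twisting by $\cL$ proves $(*)$.

Next we show that $M(\cF)(1)\in\mathfrak C$ for all $\cF\in\mathfrak C$. Since $M$ is exact, it suffices to treat $\cF=\cA(d)[(s-d)_+]$. If $s\le d$, then $(*)$ applies. Indeed, $\cQ_{L_i}^\vee\otimes\det\cQ_{L_i}$ is an exterior power of $\cQ_{L_i}$, and $\cS_{L_i}\otimes\det\cQ_{L_i}$ is an exterior power of $\cS_{L_i}^\vee$. If $s>d$, we use the triangle
\[
\cA(d+1)[s-d-1]\to M(\cF)(1)\to R\Gamma(\cF)\otimes\cO(1),
\]
whose outer terms lie in $\mathfrak C$.

Finally, let $\mathfrak G$ be the class of coherent sheaves $\cF$ such that $M(\cF)(1)\in\mathfrak C$ and $H^j(\cF(d))=0$ for all $j>0$ and $d\ge0$. We have just shown that it contains every sheaf in $\mathfrak C$, and in particular $\cL$. For $\cF\in\mathfrak G$, the object $M(\cF)$ is the complex $H^0(\cF)\otimes\cO\to\cF$ in degrees $0$ and $1$. It has no cohomology in degree $1$, because $M(\cF)(1)\in\mathfrak C$. So $\cF$ is globally generated, and $M_\cF(1)=M(\cF)(1)$ is a sheaf in $\mathfrak C$, hence in $\mathfrak G$.

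It remains to treat the logarithmic forms. Resolve $\bw^q\cS_L^\vee$ by the bundles $\Sym^b\cQ_L^\vee\otimes\bw^{q-b}\kk^E$. Lemma~\ref{lem:words} then gives $H^j(W,\bw^q\cS_L^\vee(d))=0$ for $j>0$ and $d\ge0$. By $(*)$, the bundle $\bw^q\cS_L^\vee|_W$ lies in $\mathfrak G$, and so does its summand $\Omega^q(\log\partial W)$.
\end{proof}

\section{Questions}\label{sec:questions}

\subsection{Small characteristic}
We used the assumption on $\kk$ only to treat exterior and symmetric powers as summands of tensor powers, and to write \eqref{eq:res} with symmetric powers. In general that resolution involves divided powers, which our argument does not control.

\begin{ques}
Is $R_L$ Koszul when $0<\operatorname{char}\kk\le n$?
\end{ques}

\subsection{Degenerations}
Visible contours of generic arrangements degenerate to the stable pairs of \cite{HKT06}. The Koszul property need not be preserved under specialization.

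\begin{ques}
Is the log canonical ring of every such stable pair Koszul?
\end{ques}

\end{document}
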